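\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\S\thesection-\alph{subsection}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\ba{{\mathbf a}}
\def\pw{{\mathsf p}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\Fr{\operatorname{Fr}}
\def\pr{\operatorname{pr}}
\def\sgn{\operatorname{sgn}}
\def\Hom{\operatorname{Hom}}
\def\Gr{\operatorname{Gr}}
\def\Ver{\operatorname{Ver}}

\begin{document}

\title[Brauer characters of $S_\infty$ and $\widehat S_\infty$]
{Brauer characters of $S_\infty$ and $\widehat S_\infty$, inductive
systems and symmetric tensor categories}
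\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the indecomposable Brauer characters of finite rank of the
infinite symmetric group and of its double cover. This determines the
multiplicative inductive systems of symmetric groups in every positive
characteristic, and gives a positive cyclotomic dimension function on
every symmetric tensor category of moderate growth.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Th}, Thoma found all indecomposable characters of the infinite
symmetric group $S_\infty=\bigcup_n S_n$. Vershik and Kerov later
recognized his list as the boundary of the branching graph of the
groups $S_n$ over $\C$, see \cite{KV}. The corresponding problem for
the double cover $\widehat S_\infty$ was solved by Nazarov \cite{N}.

Over a field of characteristic $p>0$ the branching graph itself is not
known explicitly. Kleshchev \cite{K} computed the socle of the
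restriction of an irreducible module from $S_n$ to $S_{n-1}$, and
Lascoux, Leclerc and Thibon \cite{LLT} identified the answer with a
crystal of type $A_{p-1}^{(1)}$. Brundan and Kleshchev \cite{BK} did
the same for $\widehat S_n$, where the crystal has type
$A_{p-1}^{(2)}$. These rules control only some of the composition
factors of a restriction. The others are bound up with the
decomposition numbers, a problem left open in \cite{BK}.

The study of the modular graph at infinity began with Zalesskii's
\emph{inductive systems}, which correspond to the semiprimitive ideals
of the group algebra of $S_\infty$ \cite{Z}. Baranov and Kleshchev
\cite{BaK} found the minimal ones for $p>2$, and the case $p=2$ is the
subject of recent work of Coulembier \cite{C3}. A new source of
examples appeared with the symmetric tensor categories $\Ver_{p^r}$ of
Benson, Etingof and Ostrik \cite{BEO} and Coulembier \cite{C1}, since
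each object of such a category gives rise to an inductive system
\cite{C2}. It is conjectured in \cite{BEO} that every symmetric tensor
category of moderate growth has a fibre functor to
$\Ver_{p^\infty}=\bigcup_r\Ver_{p^r}$. This was proved for fusion
categories by Ostrik \cite{O}, and for Frobenius exact categories by
Coulembier, Etingof and Ostrik \cite{CEO}.

In this article, we determine all the points of the boundary of the
modular branching graph whose support is not the whole graph, for
$S_\infty$ and for $\widehat S_\infty$. The answer is explicit even
though the edges of the graph are not. It has an infinite family of
discrete parameters with no counterpart over $\C$, and they are the
ones suggested by $\Ver_{p^\infty}$.

To state the results, fix an algebraically closed field $F$ of
characteristic $p>0$, and write $D^\la$ for the irreducible
$FS_n$-module labelled by a $p$-regular partition $\la$ of $n$. A
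\emph{Brauer character of $S_\infty$} is a function $\beta$ on the
elements of order prime to $p$, with $\beta(1)=1$, whose restriction to
each $S_n$ is a non-negative real combination of irreducible Brauer
characters. These functions form a convex set, and its extreme points
are called \emph{indecomposable}. We say that $\beta$ has \emph{finite
rank} if some $D^\la$ occurs with coefficient zero. Over $\C$, this
condition selects the Thoma characters having finitely many non-zero
parameters, of sum $1$.

Let $\A$ be the set of sequences $\ba=(a_1,a_2,\dots)$ of integers,
almost all equal to $1$, with $1\le a_1\le p-1$ and $1\le a_r\le p$ for
$r\ge2$. For $k$ prime to $p$, put
$$
\chi_\ba(k)=\prod_{r\ge1}\frac{\sin(a_rk\pi/p^r)}{\sin(k\pi/p^r)}.
$$
Our first theorem is proved in \ref{sA}.

\begin{ThmA}
The indecomposable Brauer characters of $S_\infty$ of finite rank are
precisely the functions
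$$
\beta(g)=\prod_{k\ge2}
\Big(\sum_{j=1}^N\alpha_j^k\,\chi_{\ba_j}(k)\Big)^{m_k(g)},
$$
where $m_k(g)$ is the number of $k$-cycles of $g$, and $\ba_j\in\A$ and
$\alpha_j>0$ satisfy $\sum_j\alpha_j\chi_{\ba_j}(1)=1$. The pairs
$(\alpha_j,\ba_j)$ are determined by $\beta$ up to order.
\end{ThmA}

Thoma's two families of parameters correspond to $\ba=(1,1,1,\dots)$
and $\ba=(p-1,1,1,\dots)$. The sequences $(a,1,1,\dots)$ give modular
versions of Wenzl's traces \cite{W}. For $p=2$, the sequence
$(1,2,1,\dots)$ gives the reduction of the basic spin character.

An \emph{inductive system} is a set $\Phi=\bigcup_{n\ge0}\Phi_n$, where
$\Phi_n$ is a non-empty set of $p$-regular partitions of $n$ which
labels exactly the composition factors of the restrictions to $S_n$ of
the $D^\nu$, $\nu\in\Phi_{n+1}$. It is \emph{proper} if it omits some
$p$-regular partition. It is \emph{multiplicative} if, for all
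$\la\in\Phi_m$ and $\mu\in\Phi_n$, the module $D^\la\boxtimes D^\mu$ is
a composition factor of the restriction of some $D^\nu$ with
$\nu\in\Phi_{m+n}$. The $D^\la$ occurring in a Brauer character form an
inductive system, its \emph{support}. The support of the character in
Theorem~A depends only on $\chi=\sum_j\chi_{\ba_j}$, and we denote it
by $\Phi(\chi)$. The second theorem is proved in \ref{sB}.

\begin{ThmB}
The map $\chi\mapsto\Phi(\chi)$ is a bijection from the set of
non-empty finite sums of the functions $\chi_\ba$ $(\ba\in\A)$ to the
set of proper multiplicative inductive systems.
\end{ThmB}

The $\chi_\ba$ form a $\Z$-basis of a ring $\mathcal R$ of functions.
The numbers $\chi_\ba(1)$ are the Frobenius--Perron dimensions of the
simple objects of $\Ver_{p^\infty}$, see \cite{BEO}. So the next result,
proved in \ref{sC}, is a form of the conjecture of Benson, Etingof and
Ostrik at the level of Grothendieck rings.

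\begin{ThmC}
Let $\mathcal C$ be a symmetric tensor category over $F$ of moderate
growth. There is a ring homomorphism
$\Gr(\mathcal C)\to\mathcal R$, $[X]\mapsto\chi_X$, such that for each
$X\ne0$ the function $\chi_X$ is a non-empty sum of $\chi_\ba$'s, and
$\Phi(\chi_X)$ labels the irreducible $FS_n$-modules involved in the
tensor powers $X^{\otimes n}$. In particular, $X\mapsto\chi_X(1)$ is a
dimension function which is at least $1$ on non-zero objects and takes
values in $\Z[2\cos(\pi/p^r):r\ge1]$.
\end{ThmC}

Finally, suppose that $p=2\ell+1$ is odd. Spin Brauer characters of
$\widehat S_\infty$ are defined as above, using the irreducible spin
modules classified in \cite{BK}. Let $\sigma$ be the basic spin
character of $\widehat S_\infty$. In \S\ref{spin} we prove:

\begin{ThmD}
The indecomposable spin Brauer characters of $\widehat S_\infty$ of
finite rank are precisely the products $\sigma\beta$, where $\beta$ is
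as in Theorem~A and the first entry of each $\ba_j$ is at most $\ell$.
Different such $\beta$ give different characters.
\end{ThmD}

The proof of Theorem~A runs as follows. A character of finite rank is
the evaluation of symmetric functions at a finite multiset $t$ of
complex numbers, at which all projective characters are non-negative.
We split the $p$th powers of the elements of $t$ into smaller multisets
$\Fr_at$. After adding some very small elements to $t$, the most
unbalanced block on which evaluation is non-zero becomes a RoCK block.
Its decomposition matrix, found by Turner, shows that the $\Fr_at$
satisfy a stronger positivity condition. An averaging identity then
recovers $t$ from the $\Fr_at$, and the argument can be repeated.

We do not classify the characters of infinite rank. We expect that they
are obtained by allowing infinite sums in Theorem~A, with
$\sum_j\alpha_j\chi_{\ba_j}(1)\le1$. Nor do we construct the fibre
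functor conjectured in \cite{BEO}.

\vspace{2mm}
\noindent
{\bf Acknowledgements.}
The one deep result used below is Turner's theorem \cite{Tu}. The
ring-theoretic approach to characters is due to Kerov and Vershik
\cite{KV}, and the operations $\Fr_a$ imitate Ostrik's Frobenius
functor \cite{O}. Lemma~\ref{det}(ii) is a relative of Littlewood's
factorization of Schur functions at roots of unity. The vanishing
condition in Lemma~\ref{point} comes from \cite{FJMM}, the end of the
proof of Proposition~\ref{red} resembles a Perron--Frobenius argument
of Rietsch \cite{R}, and the proof of Lemma~\ref{exp} is Latyshev's
argument \cite{L} for Regev's codimension theorem.

\section{Brauer characters and points}

\subsection{Symmetric functions}\label{sf}
Let $\Lambda$ be the algebra of symmetric functions over $\C$, with
Schur functions $s_\la$, elementary symmetric functions $e_k$ and power
sums $\pw_k$. We write $h(\la)$ for the number of parts of $\la$ and
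$\la'$ for its transpose. From now on \emph{regular} and \emph{core}
mean $p$-regular and $p$-core.

Let $L_\mu\in\Lambda$ be the character of the irreducible polynomial
$GL_N(F)$-module $L(\mu)$, for $N$ large, and let $\nabla(\nu)$ be the
dual Weyl module. For every partition $\mu$, set
$$
T_\mu=\sum_\nu[\nabla(\nu'):L(\mu')]\,s_\nu .
$$
These are the characters of the indecomposable tilting modules
\cite{D}. Thus $T_\mu$ is $s_\mu$ plus a combination of $s_\nu$'s with
$\nu\lhd\mu$, we have $T_{(1^k)}=e_k$, and the dual Cauchy identity
reads
\begin{equation}\label{cauchy}
\prod_{i,j}(1+x_iy_j)=\sum_\mu T_\mu(x)L_{\mu'}(y).
\end{equation}
If $\la$ is regular we write $P_\la$ for $T_\la$. By the Schur functor
\cite[ch.~6]{G}, it is the Frobenius characteristic of the ordinary
character of the projective cover of $D^\la$. Let $K$ and $K^+$ be the
sets of combinations of the $P_\la$ with coefficients in $\Z$ and in
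$\Z_{\ge0}$, respectively. For a core $\rho$, let $\pr_\rho$ be the
projection of $\Lambda$ onto the span of the $s_\la$ with core $\rho$
which kills the other Schur functions.

A \emph{point} is a finite multiset $t$ of non-zero complex numbers,
and $|t|$ is its size. We write $t\sqcup t'$ for the union of two
points and $t\cdot t'$ for the multiset of all products. Symmetric
functions can be evaluated at points, and $T_\mu(t)=0$ if
$h(\mu)>|t|$. The following facts are standard.
\begin{itemize}
\item[(K1)] The $P_\la$ are a basis of $\C[\pw_k:p\nmid k]$. The set
$K^+$ is closed under multiplication, and
$\pw_1^n=\sum_{\la\vdash n}(\dim D^\la)P_\la$.
\item[(K2)] Each of $P_\la(t\sqcup t')$ and $P_\la(t\cdot t')$ is a sum
of terms $P_\mu(t)P_\nu(t')$, where the pairs $(\mu,\nu)$ do not depend
on $t,t'$. Indeed, restriction to Young subgroups and induction from
$S_n$ to $S_n\times S_n$ preserve projectives.
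\item[(K3)] If $\rho$ is a core then $s_\rho=P_\rho$. For $f\in K^+$,
both $\pr_\rho f$ and $f-\pr_\rho f$ lie in $K^+$.
\end{itemize}

Call a point $t$ \emph{positive} if $P_\la(t)\ge0$ for all regular
$\la$, and \emph{strongly positive} if $T_\mu(t)\ge0$ for all $\mu$.
Put
$$
\Phi(t)=\{\la\text{ regular}\mid P_\la(t)\ne0\},\qquad
\Sigma(t)=\{\mu\mid T_\mu(t)\ne0\}.
$$
By (K2), unions, products and positive real multiples of positive
points are positive.

A \emph{coset} is the set of all $p$th roots of a non-zero number.
Removing a coset from $t$ does not change $f(t)$ for $f\in K$. A point
is \emph{reduced} if it contains no coset.

\begin{Lemma}\label{redeq}
Two reduced points at which $\pw_k$ takes the same value for every $k$
prime to $p$ are equal.
\end{Lemma}

\begin{proof}
Let $c(x)$ be the difference of the multiplicities of $x$ in the two
points, and let $\omega=e^{2\pi i/p}$. Then
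$\sum_x(c(x)-c(\omega x))x^k=0$ for all $k\ge1$, so $c$ is constant on
cosets. Each multiplicity function has a zero on every coset, hence
$c=0$.
\end{proof}

\subsection{The ring theorem}
A Brauer character $\beta$ of $S_\infty$ is the same thing as an
additive map $\phi:K\to\R$ with
\begin{equation}\label{harm}
\phi(1)=1,\qquad\phi(\pw_1f)=\phi(f)\quad(f\in K),\qquad
\phi(K^+)\subseteq\R_{\ge0}.
\end{equation}
Here $\phi(P_\la)$ is the coefficient of $D^\la$ in $\beta$. Extending
$\phi$ linearly, $\phi(\pw_{\mu_1}\pw_{\mu_2}\cdots)$ is the value of
$\beta$ on the cycle type $\mu$. We identify $\beta$ with $\phi$. By
(K1) we have $0\le\phi(P_\la)\le1$, so the Brauer characters form a
compact convex set. We recall the ring theorem of \cite{KV}.

\begin{Lemma}\label{ring}
A Brauer character $\phi$ is indecomposable if and only if it is a ring
homomorphism.
\end{Lemma}

\begin{proof}
For regular $\la\vdash n$ we have
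$\phi(f)=\phi(P_\la f)+\phi((\pw_1^n-P_\la)f)$, and each summand is a
non-negative multiple of a Brauer character. If $\phi$ is extreme it
follows that $\phi(P_\la f)=\phi(P_\la)\phi(f)$. Conversely, write a
homomorphism $\phi$ as an average of extreme points $\psi$. Then
$\psi(P_\la)$ has variance $\phi(P_\la^2)-\phi(P_\la)^2=0$, so the
average is concentrated at $\phi$.
\end{proof}

\subsection{Proper inductive systems}
The following boundedness property is known, but we include the short
proof.

\begin{Lemma}\label{rows}
If an inductive system $\Phi$ omits a regular partition of $k$, then
$h(\la)\le(p-1)(k-1)$ for all $\la\in\Phi$.
\end{Lemma}

\begin{proof}
Suppose $\la\in\Phi$ has $h>(p-1)(k-1)$ parts. Since $\la$ is regular,
it contains the nodes $(h-(p-1)j,1+j)$ for $0\le j<k$, which lie in one
ladder. Starting from $S_0$, apply $i$-induction according to the
residues of the nodes of $\la$, one ladder after another. The result is
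projective, and its character is a positive multiple of $s_\la$ plus
terms $s_\nu$ with $\nu\lhd\la$ \cite[Lemma~6.4]{LLT}. So it has
$P_\la$ as a summand.

By Frobenius reciprocity, some $k$ consecutive Jucys--Murphy elements
have a non-zero simultaneous generalized eigenspace on $D^\la$ in which
all their eigenvalues are equal. By Kato's theorem, such a module over
the degenerate affine Hecke algebra is free over $FS_k$, see
\cite[\S3.2.2]{CR}. Hence the restriction of $D^\la$ to $S_k$ involves
every irreducible module, a contradiction.
\end{proof}

Thus $\dim D^\la\le m^{|\la|}$ on a proper system, where $m$ bounds the
number of parts. On the other hand, no exponential bound holds for all
$\la$. Indeed, the core $((p-1)r,\dots,2(p-1),p-1)$, of size $n$, has
all hook lengths $O(\sqrt n)$. Therefore:
\begin{equation}\label{growth}
\Phi\text{ is proper}\iff
\text{for some $C$, $\dim D^\la\le C^{|\la|}$ for all }\la\in\Phi .
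\end{equation}

\begin{Lemma}\label{point}
Every indecomposable Brauer character $\phi$ of finite rank is the
evaluation at a reduced positive point.
\end{Lemma}

\begin{proof}
By Lemma~\ref{rows}, there is a largest $m$ such that
$\phi(P_\kappa)\neq0$ for some $\kappa$ with $m$ parts. Let $\Lambda_m$
be the algebra of symmetric polynomials in $m$ variables and $K_m$ the
span of the image of $K$ in it. The $P_\la$ with $h(\la)\le m$ have
distinct leading monomials $x^\la$, and the others map to zero. So
$\phi$ defines a homomorphism $K_m\to\C$.

Let $I$ be the ideal of all $f\in\Lambda_m$ which vanish whenever $p$
of the variables form a coset. (If $m<p$ then $I=\Lambda_m$.) It
contains every $P_\la$ with $h(\la)>m-p$. We claim that these span $I$.

Take $0\ne f\in I$ with lexicographically leading monomial
$x_1^{\la_1}\cdots x_m^{\la_m}$, and suppose that
$\la_{i+1}=\dots=\la_{i+p}=c$. The coefficient $f_1$ of
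$x_1^{\la_1}\cdots x_i^{\la_i}$ in $f$ is symmetric in the remaining
variables, has degree $c$ in each, and vanishes on cosets. But if we
substitute $x_{i+j}=\omega^jy$ for $1\le j\le p$, the coefficient of
$y^{pc}$ is a root of unity times the coefficient of
$(x_{i+1}\cdots x_{i+p})^c$ in $f_1$, which is non-zero. This
contradiction shows that $\la$ is regular with $h(\la)>m-p$.
Subtracting a multiple of $P_\la$ and repeating proves the claim.

In particular $P_\kappa\Lambda_m\subseteq I\subseteq K_m$. The formula
$f\mapsto\phi(P_\kappa f)/\phi(P_\kappa)$ therefore extends $\phi$ to a
homomorphism $\Lambda_m\to\C$, which is evaluation at some $m$-tuple of
complex numbers. Now discard zeros and cosets.
\end{proof}

\subsection{Standard points}\label{std}
Let $\zeta_r=e^{\pi i/p^r}$. For $1\le a\le p$ define the point
$$
[a]_r=\{\zeta_r^{a-1},\zeta_r^{a-3},\dots,\zeta_r^{1-a}\}.
$$
For a sequence $\ba=(a_1,a_2,\dots)$ with $1\le a_r\le p$ and almost
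all $a_r=1$, put $[\ba]=[a_1]_1\cdot[a_2]_2\cdots$. Note that $a_1=p$
is allowed here. For $\ba\in\A$ and $p\nmid k$ we have
$\pw_k([\ba])=\chi_\ba(k)$.

A point is \emph{standard} if it has the form
$\bigsqcup_j\alpha_j[\ba_j]$ with $\alpha_j>0$, and \emph{unitary} if
all its elements have modulus $1$. The elements of $[\ba]$ have
arguments in $(-\pi,\pi)$, the largest being $\sum_r(a_r-1)\pi/p^r$.
This number determines $\ba$. Hence the pairs $(\alpha_j,\ba_j)$ are
determined by the point.

A standard point is reduced if and only if all $\ba_j\in\A$. Indeed, in
that case all arguments are less than $(p-1)\pi/p$ in absolute value,
while $[p]_1$ is a coset. Together with Lemma~\ref{redeq}, this shows
that the functions $\chi_\ba$ $(\ba\in\A)$ are linearly independent.

If a point $t$ has no negative real element, let $t^{1/p}$ be the
multiset of principal $p$th roots of its elements. Then
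\begin{equation}\label{shift}
[a]_1\cdot(\alpha[\ba])^{1/p}=\alpha^{1/p}\,[(a,a_1,a_2,\dots)].
\end{equation}

\begin{Lemma}\label{stdpos}
Standard points are positive. If $t$ is standard and unitary, then each
$P_\la(t)$ is either $0$ or at least $1$.
\end{Lemma}

\begin{proof}
By (K2) it is enough to prove the second statement for $t=[a]_r$. The
irreducible $SL_2(F)$-module $W$ of dimension $a\le p$ is tilting, so
the summands of $W^{\otimes n}$ are tilting too. One of these summands
has character $P_\la(z^{a-1},\dots,z^{1-a})$. So it suffices to show
that the character $\tau_n(z)$ of each indecomposable tilting module is
$0$ or at least $1$ at $z=\zeta_r$. By \cite{D},
$$
\tau_n=\frac{z^{n+1}-z^{-n-1}}{z-z^{-1}}\quad(n<p),\qquad
\tau_{p-1+b+pn}(z)=\tau_{p-1}(z)\,c_b(z)\,\tau_n(z^p)\quad(0\le b<p),
$$
where $c_0=1$ and $c_b=z^b+z^{-b}$ for $b>0$. If $n<p$ then
$\tau_n(\zeta_r)\ge1$, except that $\tau_{p-1}(\zeta_1)=0$. This
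settles $r=1$. For $r\ge2$ we have $c_b(\zeta_r)\ge1$ and
$\zeta_r^p=\zeta_{r-1}$, and we finish by induction on $r$.
\end{proof}

\section{Frobenius reduction}

\subsection{Layers}
Fix non-zero complex numbers $u_1,\dots,u_N$ and integers
$1\le a_1\le\dots\le a_N\le p$, and let $m=\sum_ia_i$. A
\emph{configuration} is a tuple $J=(J_1,\dots,J_N)$, where $J_i$ is a
set of $a_i$ distinct $p$th roots of $u_i$. We also regard $J$ as the
point $\bigsqcup_iJ_i$. It is \emph{nested} if $J_i\subseteq J_j$
whenever $i<j$ and $u_i=u_j$.

For $0\le c<p$, let $v_c$ be the multiset $\{u_i\mid a_i\ge p-c\}$ and
let $n_c=|v_c|$. Thus $v_0\subseteq\dots\subseteq v_{p-1}$ and
$\sum_cn_c=m$. We display a partition $\la$ with at most $m$ parts on
an abacus with runners $0,\dots,p-1$, placing beads at the positions
$b_j=\la_j+m-j$ for $1\le j\le m$. Let $\rho$ be the core with $n_c$
beads on runner $c$. If $\la$ has core $\rho$, let
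$(\la^0,\dots,\la^{p-1})$ be its $p$-quotient. Let $\sgn(\la)$ be $-1$
raised to the sum of the leg lengths of the $p$-hooks removed in
passing from $\la$ to $\rho$.

Every point $t$ comes from a nested configuration, unique up to order.
Its members are the non-empty sets
$\{x\mid x^p=u,\ x\text{ occurs at least $h$ times in }t\}$, for
$u\in\C^\times$ and $h\geq1$. We call these the \emph{layers} of $t$,
write $\rho(t)$ for the corresponding core, and define points
$$
\Fr_at=\{(-1)^{a-1}u_i\mid a_i=a\}\qquad(1\le a\le p).
$$
For example, $\Fr_a(y[a]_1)=\{y^p\}$. If $t$ is reduced then $n_0=0$,
so $\rho(t)$ has exactly $|t|$ parts.

\subsection{Some determinants}
Keep the above notation.

\begin{Lemma}\label{det}
Let $J$ be a configuration.
\begin{enumerate}
\item[(i)] If $J$ is nested then $s_\rho(J)\ne0$.
\item[(ii)] If $\la$ has core $\rho$, then
$s_\la(J)=\sgn(\la)\,s_\rho(J)\prod_cs_{\la^c}(v_c)$.
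\item[(iii)] There are real numbers $\theta(J')>0$, one for each
configuration $J'$, with
$$
\big(\pr_\rho(s_\rho f)\big)(J)=s_\rho(J)\sum_{J'}\theta(J')f(J')
\qquad(f\in\Lambda).
$$
\item[(iv)] If $s_\la(J)\ne0$ then, for each $c$, the partition $\la$
has at most $n_c+\dots+n_{p-1}$ beads on the runners $c,\dots,p-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Assume first that the $u_i$ are distinct. If $h(\la)>m$ then
$s_\la(J)=0$, and if moreover $\la$ has core $\rho$ then
$h(\la^c)>n_c$ for some $c$. So we need only consider $\la$ with at
most $m$ parts.

Introduce the square matrices
$$
A_\la(J)=(x^{b_j})_{x\in J,\,1\le j\le m},\qquad
U_i^{\pm}(J)=(x^{\pm c})_{x\in J_i,\ p-a_i\le c<p}.
$$
Then $s_\la(J)=\det A_\la(J)/\det A_\varnothing(J)$. Let $Z_\la$ be the
$m\times m$ matrix with rows labelled by the pairs $(i,c)$ with
$p-a_i\le c<p$, whose entry in row $(i,c)$ and column $j$ is
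$$
\frac1p\sum_{x^p=u_i}x^{b_j-c}=
\begin{cases}u_i^{(b_j-c)/p}&\text{if }b_j\equiv c\pmod p,\\
0&\text{otherwise.}\end{cases}
$$
Sorting its rows by $c$ and its columns by runner makes $Z_\la$ block
diagonal. Hence $\det Z_\la=0$ unless $\la$ has core $\rho$, and in
that case
\begin{equation}\label{z}
\det Z_\la=\sgn(\la)\det Z_\rho\prod_cs_{\la^c}(v_c),\qquad
\det Z_\rho=\pm\prod_{i<j}(u_i-u_j)^{a_i}.
\end{equation}

Multiply the rows of $A_\la(J)$ belonging to $J_i$ by $U_i^+(J)^{-1}$,
for every $i$. Row $(i,c)$ of the result agrees with that of $Z_\la$ in
all columns on runners $\ge p-a_i$, and in particular on runners
$\ge c$. So if $\la$ has core $\rho$, the result is block triangular
with the same diagonal blocks as $Z_\la$. Thus
\begin{equation}\label{a}
\det A_\la(J)=\det Z_\la\prod_i\det U_i^+(J).
\end{equation}
Now (ii) follows from \eqref{z} and \eqref{a}. Taking $\la=\rho$ and
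cancelling Vandermonde factors, we also get
\begin{equation}\label{srho}
s_\rho(J)=\pm\prod_i\prod_{x\in J_i}x^{p-a_i}\cdot
\prod_{i<j}\ \prod_{x\in J_i}\ \prod_{y^p=u_j,\ y\notin J_j}(x-y).
\end{equation}

Define a linear form $\Psi$ on $\Lambda$ by
$\Psi(s_\la)=\det Z_\la/\det Z_\rho$ for $h(\la)\le m$, and
$\Psi(s_\la)=0$ otherwise. By \eqref{a},
$(\pr_\rho f)(J)=s_\rho(J)\Psi(f)$. The Cauchy--Binet formula gives
$$
\det Z_\la=p^{-m}\sum_{J'}\det A_\la(J')\prod_i\det U_i^-(J'),
$$
and therefore
$$
\Psi(f)=\frac{p^{-m}}{\det Z_\rho}\sum_{J'}f(J')\det A_\varnothing(J')
\prod_i\det U_i^-(J').
$$
Replace $f$ by $s_\rho f$ and use \eqref{a} for $\la=\rho$. This yields
(iii) with
$$
\theta(J')=p^{-m}\prod_i\det U_i^+(J')\det U_i^-(J')
=p^{-m}\prod_i\prod_{\{x,y\}\subseteq J'_i,\ x\neq y}|1-x/y|^2>0.
$$

For (iv), consider the columns of $A_\la(J)$ on runners $\ge c$. Their
restrictions to the rows in $J_i$ span a space of dimension at most
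$\min(a_i,p-c)$. So these columns have rank at most
$\sum_i\min(a_i,p-c)=n_c+\dots+n_{p-1}$.

For arbitrary $u_i$, replace each $J_i$ by $z_iJ_i$ and each $u_i$ by
$z_i^pu_i$ with generic $z_i$, and let $z_i\to1$. The numbers
$\theta(J')$ do not change. So (ii), (iii), (iv) and \eqref{srho} hold
in general, and (i) follows from \eqref{srho}.
\end{proof}

\subsection{RoCK blocks}
Let $w\ge1$, and let $\rho$ be a core having an abacus display in which
runner $c$ has at least $w-1$ more beads than runner $c-1$, for all
$1\le c<p$. The block of weight $w$ with core $\rho$ is called a RoCK
block. Fix $1\le c<p$, and let $\rho(\beta,\alpha)$ denote the
partition with core $\rho$ whose quotient has $\beta$ on runner $c-1$,
$\alpha$ on runner $c$, and empty partitions elsewhere. We need the
following columns of the decomposition matrix.

\begin{Theorem}[Turner]\label{turner}
For every partition $\mu$ of $w$, the partition
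$\la=\rho(\varnothing,\mu)$ is regular and
$$
P_\la=\sum_{\nu\vdash w}[\nabla(\nu'):L(\mu')]
\sum_{\alpha,\beta}c^\nu_{\alpha,\beta}\,s_{\rho(\beta',\alpha)},
$$
where the $c^\nu_{\alpha,\beta}$ are the Littlewood--Richardson
coefficients.
\end{Theorem}

This is a special case of \cite[Theorem~132, Corollary~134]{Tu}. The
inner sum is the canonical basis vector computed by Chuang and Tan
\cite{CT} and Leclerc and Miyachi \cite{LM}, and the outer sum is the
adjustment matrix. See also \cite{EK} for the underlying Morita
equivalence.

\begin{Lemma}\label{limit}
Let $t$ be a reduced point, let $1\le a<p$ and let $\mu\vdash w\geq1$.
Let $b$ be the union of $2w$ copies of each of $[1]_1,\dots,[p-1]_1$,
and put $t_\eps=t\sqcup\eps b$. There are a core $\rho$ and a regular
partition $\la$, depending only on $\rho(t)$, $a$ and $\mu$, such that
$s_\rho(t_\eps)\ne0$ for small $\eps>0$ and
$$
T_\mu(\Fr_at)=\lim_{\eps\to0^+}P_\la(t_\eps)/s_\rho(t_\eps).
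$$
\end{Lemma}

\begin{proof}
We have $[a']_1\subset[a'+2]_1$. So for small $\eps>0$ the layers of
$t_\eps$ are those of $t$ together with $2w$ copies of each
$\eps[a']_1$. Thus $\Fr_at_\eps$ is the union of $\Fr_at$ and $2w$
copies of $\eps^p$. Use the notation $v_c,n_c,\rho$ for $t_\eps$. Then
$s_\rho(t_\eps)\ne0$ by Lemma~\ref{det}(i), and $n_c-n_{c-1}\ge2w$ for
$1\le c<p$. In particular Theorem~\ref{turner} applies. Take $c=p-a$
and $\la=\rho(\varnothing,\mu)$.

In this block, a bead moving one step along runner $c'$ jumps over one
bead on each runner to its right and over none to its left. Hence
$\sgn\rho(\beta',\alpha)=(-1)^{(a-1)|\alpha|+a|\beta|}$. Put
$X=(-1)^{a-1}v_c$ and $Y=(-1)^{a-1}v_{c-1}$. Then $Y\subseteq X$ and
$X\setminus Y=\Fr_at_\eps$. By Lemma~\ref{det}(ii),
$$
\sum_{\alpha,\beta}c^\nu_{\alpha,\beta}\,
\frac{s_{\rho(\beta',\alpha)}(t_\eps)}{s_\rho(t_\eps)}
=\sum_{\alpha,\beta}c^\nu_{\alpha,\beta}(-1)^{|\beta|}
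s_\alpha(X)s_{\beta'}(Y)=s_\nu(X\setminus Y).
$$
So $P_\la(t_\eps)/s_\rho(t_\eps)=T_\mu(\Fr_at_\eps)$. Now let
$\eps\to0$.
\end{proof}

\subsection{The reduction step}
We treat reduced points first.

\begin{Proposition}\label{red}
Let $t$ be a reduced positive point. Then each $\Fr_at$ is strongly
positive and has no negative real element, and
\begin{equation}\label{recover}
t=\bigsqcup_a\,[a]_1\cdot(\Fr_at)^{1/p}.
\end{equation}
\end{Proposition}

\begin{proof}
In Lemma~\ref{limit}, the point $t_\eps$ is positive by
Lemma~\ref{stdpos}, and $s_\rho\in K^+$. So $\Fr_at$ is strongly
positive. A strongly positive point $s$ has no negative real element,
because $\prod_{x\in s}(1+xz)=\sum_ke_k(s)z^k$ has no positive root.

Let $J$ be the configuration of layers of $t$ and $\rho=\rho(t)$, so
that $s_\rho(t)>0$. By (K3),
$0\le(\pr_\rho(s_\rho\pw_1^n))(t)\le s_\rho(t)\pw_1(t)^n$. So
Lemma~\ref{det}(iii) gives
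$$
0\le\sum_{J'}\theta(J')\,\pw_1(J')^n\le\pw_1(t)^n\qquad(n\ge0).
$$
As all $\theta(J')$ are positive, no pole cancels in
$\sum_{J'}\theta(J')/(1-z\pw_1(J'))$. Comparing radii of convergence,
we get $|\pw_1(J')|\le\pw_1(t)$ for every configuration $J'$.

Apply this to the configurations which differ from $J$ only in the
$i$th place. It shows that $J_i$ consists of $a_i$ of the $p$th roots
of $u_i$ with the largest possible real parts. These form an arc
$y[a_i]_1$ whose midpoint $y$ satisfies $|\arg y|\le\pi/p$. Since
$y^p=(-1)^{a_i-1}u_i$ belongs to $\Fr_{a_i}t$, it is not a negative
real number, and $y$ is its principal $p$th root.
\end{proof}

\begin{Proposition}\label{strong}
The conclusions of Proposition~\ref{red} hold for every strongly
positive point $t$. Moreover, let $t'$ be the reduced point obtained by
removing cosets from $t$, and let $\kappa=\rho(t')$. Then for every
partition $\mu$,
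\begin{equation}\label{frp}
T_{(\kappa'+p\mu')'}(t)=s_\kappa(t')\,T_\mu(\Fr_pt).
\end{equation}
\end{Proposition}

\begin{proof}
The point $t'$ is positive and $\Fr_at=\Fr_at'$ for $a<p$. The product
of $1+xy$ over the $p$th roots $x$ of $u$ is $1+(-1)^{p-1}uy^p$. So
\eqref{cauchy} gives
$$
\sum_\nu T_\nu(t)L_{\nu'}(y)=
\Big(\sum_\la T_\la(t')L_{\la'}(y)\Big)
\Big(\sum_\mu T_\mu(\Fr_pt)L_{\mu'}(y^p)\Big).
$$
Write $\la'=\la_0+p\eta$ with $\la_0$ a $p$-restricted partition. By
Steinberg's tensor product theorem, $L_{\la'}(y)L_{\mu'}(y^p)$ is a
combination of terms $L_{\la_0+p\xi}(y)$. If $\la_0=\kappa'$ and
$\eta\ne\varnothing$ then $h(\la)>h(\kappa)=|t'|$, so $T_\la(t')=0$.
Comparing the coefficients of $L_{\kappa'+p\mu'}$ now proves
\eqref{frp}.

Since $s_\kappa(t')>0$, it follows that $\Fr_pt$ is strongly positive.
The cosets removed from $t$ make up $[p]_1\cdot(\Fr_pt)^{1/p}$, so
\eqref{recover} for $t$ follows from \eqref{recover} for $t'$.
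\end{proof}

\section{Classification theorems}

\subsection{Characters}\label{sA}
We can now determine the positive points.

\begin{Theorem}\label{main}
Every strongly positive point is standard. A reduced point is positive
if and only if it is standard.
\end{Theorem}

\begin{proof}
Let $t$ be strongly positive and argue by induction on $|t|$. We have
$|t|=\sum_aa|\Fr_at|$. If every $\Fr_at$ is smaller than $t$, then $t$
is standard by Proposition~\ref{strong}, induction and \eqref{shift}.
Otherwise $t=t_1^{1/p}$, where $t_1=\Fr_1t$ is strongly positive of the
same size, and we repeat the argument with $t_1$.

If this process stops, then some $t_r$ is standard, and so is $t$ by
\eqref{shift}. If it does not, the elements of $t$ have arguments less
than $\pi/p^r$ in absolute value for every $r$. They are then positive
real numbers, and again $t$ is standard.

The second statement follows from the first, Proposition~\ref{red},
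\eqref{shift} and Lemma~\ref{stdpos}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemmas~\ref{ring} and \ref{point}, the indecomposable Brauer
characters of finite rank are the evaluations at the reduced positive
points $t$ with $\pw_1(t)=1$. By Theorem~\ref{main}, these are the
points $\bigsqcup_j\alpha_j[\ba_j]$ with $\ba_j\in\A$ and
$\sum_j\alpha_j\chi_{\ba_j}(1)=1$. For such a point,
$\pw_k(t)=\sum_j\alpha_j^k\chi_{\ba_j}(k)$. Uniqueness follows from
Lemma~\ref{redeq} and \ref{std}.
\end{proof}

By (K2), the support $\Phi(\bigsqcup_j\alpha_j[\ba_j])$ does not depend
on the $\alpha_j$. So for $\chi=\sum_j\chi_{\ba_j}$, the system
$\Phi(\chi)$ of the introduction is $\Phi(t)$ for the unitary point
$t=\bigsqcup_j[\ba_j]$.

\subsection{Inductive systems}\label{sB}
Write $\langle f,\la\rangle$ for the coefficient of $P_\la$ in
$f\in K$. By Frobenius reciprocity, an inductive system $\Phi$ is
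multiplicative if and only if, for all $\la,\mu\in\Phi$, there is
$\nu\in\Phi$ with $\langle P_\la P_\mu,\nu\rangle\ne0$. In particular
each $\Phi(\chi)$ is multiplicative and proper.

\begin{Lemma}\label{exist}
Let $\Phi$ be a proper multiplicative inductive system, and let $P$ be
a product of $P_\la$'s with $\la\in\Phi$. There is an indecomposable
Brauer character $\phi$ with support contained in $\Phi$ and
$\phi(P)>0$.
\end{Lemma}

\begin{proof}
Let $d$ be the degree of $P$, which we may assume is positive. Let $m$
bound the number of parts in $\Phi$. Given $h\ge1$, choose $\nu\in\Phi$
with $\langle P^{2h},\nu\rangle\ne0$, and put
$c_j=\langle P^j\pw_1^{d(2h-j)},\nu\rangle$. Since $\pw_1^d-P\in K^+$,
we have
$$
m^{2dh}\ge\dim D^\nu=c_0\ge c_1\ge\dots\ge c_{2h}\ge1.
$$
So $c_{j+1}\ge m^{-2d}c_j$ for some $j<h$. For $f$ homogeneous of
degree $n\le dh$, define
$$
\phi_h(f)=\langle fP^j\pw_1^{d(2h-j)-n},\nu\rangle/c_j .
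$$
Then $\phi_h$ satisfies \eqref{harm} in degrees at most $dh$, kills
$P_\mu$ for $\mu\notin\Phi$, and has $\phi_h(P)\ge m^{-2d}$. A limit
point of the $\phi_h$ is a Brauer character supported in $\Phi$ which
is positive on $P$. The Brauer characters supported in $\Phi$ form a
closed face of the set of all Brauer characters. By the Krein--Milman
theorem, some extreme point of this face is positive on $P$.
\end{proof}

\begin{Lemma}\label{unique}
If $t,t'$ are reduced unitary positive points and $\Phi(t)=\Phi(t')$,
then $t=t'$.
\end{Lemma}

\begin{proof}
We first show, for any two reduced positive points $t,t'$ with
$\Phi(t)=\Phi(t')$, that
\begin{equation}\label{same}
\rho(t)=\rho(t')\qquad\text{and}\qquad
\Sigma(\Fr_at)=\Sigma(\Fr_at')\quad(1\le a<p).
\end{equation}
Since $\rho(t)\in\Phi(t)$, the size $|t|$ is the largest number of
parts in $\Phi(t)$. So $|t|=|t'|$. Both $s_{\rho(t)}(t')$ and
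$s_{\rho(t')}(t)$ are non-zero, hence $\rho(t)=\rho(t')$ by
Lemma~\ref{det}(iv). By Lemma~\ref{limit}, $T_\mu(\Fr_at)\ne0$ if and
only if the polynomials $P_\la(t_\eps)$ and $s_\rho(t_\eps)$ vanish to
the same order at $\eps=0$. By (K2), their coefficients are sums of
non-negative terms, so the orders depend only on $\Phi(t)$. This proves
\eqref{same}.

Next let $s,s'$ be strongly positive with $\Sigma(s)=\Sigma(s')$.
Applying \eqref{same} to their reduced parts and then using
\eqref{frp}, we get $\Sigma(\Fr_as)=\Sigma(\Fr_as')$ for all
$1\le a\le p$. We claim that $s=s'$ if both are unitary.

By Theorem~\ref{main}, they are unions of points $[\ba]$. Choose $r$
such that all entries after the $r$th in these sequences equal $1$, and
use induction on $r$. If $r=0$, both points consist of $1$'s, and their
size is the largest number of parts in $\Sigma(s)$. Suppose $r>0$. The
points $\Fr_as$ and $\Fr_as'$ are unitary and strongly positive, hence
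standard. By \eqref{recover}, \eqref{shift} and the uniqueness in
\ref{std}, they satisfy the same condition with $r-1$. So they are
equal by induction, and $s=s'$ by \eqref{recover}.

The lemma follows from \eqref{same}, the claim applied to $\Fr_at$ and
$\Fr_at'$, and \eqref{recover}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Injectivity is Lemma~\ref{unique}. Let
$\Phi=\{\la^{(1)},\la^{(2)},\dots\}$ be proper and multiplicative.
Apply Lemma~\ref{exist} to $P_{\la^{(1)}}\cdots P_{\la^{(r)}}$, and
then apply Theorem~A. We obtain a reduced unitary standard point $t_r$
with
$$
\{\la^{(1)},\dots,\la^{(r)}\}\subseteq\Phi(t_r)\subseteq\Phi .
$$
As $\rho(t_r)\in\Phi$, the sizes $|t_r|$ are bounded by
Lemma~\ref{rows}. So a subsequence converges to a unitary point $t$. By
Lemma~\ref{stdpos}, $P_\la(t)\ge1$ for $\la\in\Phi$, while $P_\la(t)=0$
for $\la\notin\Phi$. After removing cosets, $t$ is standard by
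Theorem~\ref{main}, and $\Phi(t)=\Phi$.
\end{proof}

\subsection{Tensor categories}\label{sC}
The product of two unitary standard points is unitary and positive. By
Theorem~\ref{main}, it is standard once cosets are removed. Hence the
$\Z$-span $\mathcal R$ of the $\chi_\ba$ is a ring, with non-negative
structure constants.

A \emph{symmetric tensor category} over $F$ is an $F$-linear abelian
rigid symmetric monoidal category, with $\operatorname{End}(\mathbf1)=F$
and all objects of finite length. It has \emph{moderate growth} if, for
every object $X$, the length of $X^{\otimes n}$ is bounded by an
exponential function of $n$. For a projective $FS_n$-module $P$, set
$P\{X\}=\Hom_{S_n}(P,X^{\otimes n})$, a direct sum of summands of
$X^{\otimes n}$. We say that $D^\la$ is \emph{involved} in
$X^{\otimes n}$ if $P_\la\{X\}\ne0$, where $P_\la$ stands also for the
projective cover of $D^\la$.

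\begin{proof}[Proof of Theorem C]
For $X\ne0$ let $\Phi(X)=\{\la\mid P_\la\{X\}\ne0\}$. The map
$P\mapsto[P\{X\}]$ is a ring homomorphism $K\to\Gr(\mathcal C)$ sending
$\pw_1$ to $[X]$. A tensor product of non-zero objects is non-zero, so
$\Phi(X)$ is a multiplicative inductive system. By (K1), the length of
$X^{\otimes n}$ is at least $\dim D^\la$ for $\la\in\Phi(X)_n$. So
$\Phi(X)$ is proper by \eqref{growth}. By Theorem~B there is a unique
$\chi_X$ with $\Phi(X)=\Phi(\chi_X)$. Put $\chi_0=0$.

Let $0\to X'\to X\to X''\to0$ be exact. Then $X^{\otimes n}$ has an
$S_n$-stable filtration whose factors are induced from the objects
$X'^{\otimes a}\otimes X''^{\otimes(n-a)}$. Since $P_\la$ is
projective, $[P_\la\{X\}]$ is the sum of the
$[P_\mu\{X'\}\otimes P_\nu\{X''\}]$ over the same pairs $(\mu,\nu)$ as
in the first formula of (K2). Hence $\Phi(X)=\Phi(\chi_{X'}+\chi_{X''})$.
In the same way, the second formula of (K2) gives
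$\Phi(X\otimes Y)=\Phi(\chi_X\chi_Y)$. By the injectivity in Theorem~B,
$X\mapsto\chi_X$ is additive and multiplicative. Clearly
$\chi_{\mathbf1}=1$.

Finally, $\sin(a\pi/p^r)/\sin(\pi/p^r)$ is an integer polynomial in
$2\cos(\pi/p^r)$, and it is at least $1$ for $1\le a<p^r$.
\end{proof}

\section{The double cover}\label{spin}

\subsection{Spin characters}
Assume that $p=2\ell+1$ is odd, and let $z$ be the central involution
of $\widehat S_\infty=\bigcup_n\widehat S_n$. A \emph{spin Brauer
character} is a function $\gamma$ on the elements of order prime to
$p$, with $\gamma(1)=1$, whose restriction to each $\widehat S_n$ is a
non-negative combination of Brauer characters of irreducible modules on
which $z$ acts as $-1$. It has \emph{finite rank} if one of these
modules occurs with coefficient zero. The spin Brauer characters form a
compact convex set.

We recall some facts going back to Schur, see \cite{N}. If the image of
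$g\in\widehat S_\infty$ has a cycle of even length then $g$ is
conjugate to $zg$, so every spin Brauer character vanishes on $g$. The
basic spin character $\sigma$ restricts to $\widehat S_n$ as a positive
multiple of the sum of the basic spin characters of that group. If all
cycles of $g$ have odd length, then
\begin{equation}\label{sig}
\sigma(g)^2=\prod_{k\geq2}2^{(1-k)m_k(g)}.
\end{equation}
Consequently $\gamma\mapsto\sigma\gamma$ is an injective affine map
from the spin Brauer characters to the Brauer characters of $S_\infty$.
Likewise $\sigma\beta$ is a spin Brauer character for every Brauer
character $\beta$ of $S_\infty$.

\begin{Lemma}\label{exp}
A spin Brauer character $\gamma$ has finite rank if and only if
$\sigma\gamma$ does.
\end{Lemma}

\begin{proof}
Let $B$ be the reduction modulo $p$ of a basic spin module of
$\widehat S_n$. Each $D^\la$ is a composition factor of
$(D^\la\otimes B^*)\otimes B$. So if every irreducible spin module
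occurs in $\gamma$, then every $D^\la$ occurs in $\sigma\gamma$.

Conversely, suppose $\gamma$ omits an irreducible spin module of
$\widehat S_k$, and let $D$ be an irreducible $\widehat S_n$-module
occurring in $\gamma$, with $n\ge k$. Let $\{t_w\}$ be the usual basis
of the twisted group algebra. The annihilator of $D$ contains the
primitive idempotent of the omitted module. Multiplying this by a basis
element, we find that it contains an element $\sum_{w\in S_k}c_wt_w$ in
which the longest permutation has non-zero coefficient. By conjugation,
it contains such an element for any $k$ of the $n$ letters.

Hence, if $w\in S_n$ has a decreasing subsequence of length $k$, then
$t_w$ acts on $D$ as a combination of elements $t_v$ with $v$
lexicographically smaller than $w$. Every other permutation is a union
of fewer than $k$ increasing subsequences, so there are at most
$k^{2n}$ of them. Thus $\dim D\le k^n$. The composition factors of
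$D\otimes B$ then have dimension at most $(2k)^n$, and $\sigma\gamma$
has finite rank by \eqref{growth}.
\end{proof}

\subsection{Classification}
For $\ba\in\A$, let $\Pi\ba=(p-a_1,a_2,a_3,\dots)$. Then
$\chi_{\Pi\ba}(k)=(-1)^{k-1}\chi_\ba(k)$, and exactly one of $\ba$ and
$\Pi\ba$ has first entry at most $\ell$. Extend $\Pi$ to reduced
standard points in the obvious way. Let $\beta_t$ denote the Brauer
character defined by a reduced standard point $t$ with $\pw_1(t)=1$. By
\eqref{sig},
\begin{equation}\label{double}
\sigma^2\beta_t=\beta_{\frac12(t\,\sqcup\,\Pi t)}.
\end{equation}

\begin{proof}[Proof of Theorem D]
By \eqref{double}, $\sigma\cdot\sigma\beta_t$ is indecomposable of
finite rank. So $\sigma\beta_t$ is indecomposable, because
multiplication by $\sigma$ is injective and affine, and it has finite
rank by Lemma~\ref{exp}. Suppose all the sequences in $t$ have first
entry at most $\ell$. Then $t$ can be read off from $t\sqcup\Pi t$,
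which proves the last statement of the theorem.

Conversely, let $\gamma$ be indecomposable of finite rank. By
Lemma~\ref{exp}, the support $\Phi$ of $\sigma\gamma$ is proper. Let
$\mathcal X$ be the set of Brauer characters $\phi$ of $S_\infty$
supported in $\Phi$ such that $\phi(\pw_k^2)=0$ for all even $k$ prime
to $p$. It contains $\sigma\gamma$. Lemma~\ref{ring} and the
Krein--Milman theorem show that $\phi(\pw_k^2)\ge0$ for every Brauer
character $\phi$. So $\mathcal X$ is a closed face.

By Theorem~A, an extreme point of $\mathcal X$ has the form $\beta_s$,
with $\pw_k(s)=0$ for all even $k$ prime to $p$. Then $s=\Pi s$ by
Lemma~\ref{redeq}. Hence $s=\frac12(t\sqcup\Pi t)$, where all the
sequences in $t$ have first entry at most $\ell$, and
$\beta_s=\sigma\cdot\sigma\beta_t$ by \eqref{double}.

By the Krein--Milman theorem again, all of $\mathcal X$ lies in the
image of the spin Brauer characters under multiplication by $\sigma$.
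As $\gamma$ is extreme, $\sigma\gamma$ must therefore be an extreme
point of $\mathcal X$. So $\gamma=\sigma\beta_t$ for some $t$ as above.
\end{proof}

\end{document}
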